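\documentclass[11pt,letterpaper]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{mthm}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rem*}{Remark}

\def\cC{\mathcal{C}}
\def\cO{\mathcal{O}}
\def\cV{\mathcal{V}}
\def\fa{\mathfrak{a}}
\def\bC{\mathbb{C}}
\def\bG{\mathbb{G}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bR{\mathbb{R}}
\def\one{\mathbf{1}}
\def\mmod{/\!/}
\def\ssm{\smallsetminus}
\newcommand{\lr}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\medskip\noindent{\sc #1}}
\DeclareMathOperator{\cell}{cell}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\im}{im}
\numberwithin{equation}{section}

\title{Moment measures and Bia\l ynicki-Birula strata}
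\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the moment measure conjecture for torus actions of any rank on compact K\"ahler manifolds. No positivity is needed: the proof covers all meromorphic, locally linearizable actions on compact complex manifolds, and all actions on smooth proper varieties. We also strengthen the conclusion. If an invariant open subset has a proper good quotient, then its complement is a union of Bia\l ynicki-Birula strata, and its characteristic function is a linear combination of those of the strata. In characteristic $0$ both statements fail for every connected reductive group that is not a torus.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem of moduli theory is to list the open substacks of a given stack that have a proper good moduli space. For an action of a torus $T=\bG_m^r$ on $X$, the moment measure conjecture of Bia\l ynicki-Birula and Sommese \cite{BBS87} predicts that this list can be read off from the position of the orbit closures relative to the fixed point components. The list contains non-projective quotients, so that it goes beyond GIT. In this article we show that the conjecture holds for manifolds without any polarization. We also show that one feature of GIT survives for all proper quotients: every unstable point is destabilized by a cocharacter, in a way that only depends on the component in which its limit lies.

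For $r=1$ the classification is known for meromorphic, locally linearizable actions on normal compact complex spaces \cite{BBS83,Gross} and for normal proper varieties \cite{Z1}. Geometric quotients of compact K\"ahler manifolds were classified for $r=2$ in \cite{BBS85}. We refer to \cite{BB02} for further special cases. In arbitrary rank, Heinloth and Zhang \cite[Theorem 1]{HZ} proved the conjecture for smooth proper varieties carrying a line bundle that is ample on $\bG_m$-orbit closures. Their article is our starting point. More recently, Zhang showed that a stack of finite type has only finitely many open substacks with a proper moduli space \cite{Z2}. He also showed, in characteristic $0$, that Weyl invariant proper quotients by a maximal torus induce proper quotients by a reductive group \cite{Z3}.

To state our results, let $X$ be one of the following.
\begin{itemize}
\item[(A)] A smooth proper variety over an algebraically closed field $k$, with an action of $T$.
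\item[(B)] A compact connected complex manifold, with a meromorphic and locally linearizable action of $T=(\bC^*)^r$.
\end{itemize}
A holomorphic action is \emph{meromorphic} if the closure of its graph in $(\bP^1)^r\times X\times X$ is analytic. It is \emph{locally linearizable} if every fixed point has an invariant neighborhood that is equivariantly isomorphic to an invariant neighborhood of $0$ in a representation. Both conditions hold for every holomorphic action with a fixed point on a compact K\"ahler manifold \cite{So,Sj}.

For a cocharacter $\lambda$ we write $x_\lambda:=\lim_{t\to0}\lambda(t).x$. The \emph{Bia\l ynicki-Birula strata} of $X$ are the sets
$$X^+(\lambda,Z):=\{x\in X\mid x_\lambda\in Z\},$$
where $\lambda$ is any cocharacter and $Z$ is a connected component of the fixed locus $X^\lambda$. There are finitely many of them. The \emph{cell} of a point is the fan of its orbit closure, with the maximal cones labelled by components of $X^T$. A \emph{moment measure} is a $\{0,1\}$-valued function $m$ on the set of cells that has total mass one on every subdivision of the generic cell (Definition \ref{def:mm}). It defines the set $U_{(m)}$ of points whose orbit closure contains an orbit of measure $1$.

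\begin{mthm}\label{thm:mm}
Let $X$ be as in {\rm(A)} or {\rm(B)}. For a non-empty invariant open subset $U\subseteq X$ the following are equivalent.
\begin{enumerate}
\item $U$ admits a proper good quotient.
\item $U=U_{(m)}$ for a moment measure $m$.
\item The characteristic function $\one_U$ is a $\bQ$-linear combination of characteristic functions of Bia\l ynicki-Birula strata, and the closure of each orbit of $U$ contains exactly one orbit that is closed in $U$.
\end{enumerate}
The measure $m$ is unique, and the quotient is geometric if and only if $m$ is geometric.
\end{mthm}

\begin{mthm}\label{thm:HM}
Let $X$ be as in {\rm(A)} or {\rm(B)} and let $U\subseteq X$ be an invariant open subset with a proper good quotient. Then $X\ssm U$ is a union of Bia\l ynicki-Birula strata. In other words, a point $x$ lies in $U$ if and only if for every cocharacter $\lambda$ there is a point $u\in U$ such that $x_\lambda$ and $u_\lambda$ lie in the same component of $X^\lambda$.
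\end{mthm}

\begin{rem*}
For polarized varieties the equivalence of (1) and (2) is the theorem of \cite{HZ}; see Section \ref{sec:polytopes} for the comparison of the definitions. Condition (3) and Theorem \ref{thm:HM} add to it already for projective $X$. The conjecture implies that $x\in U$ if a single point $u\in U$ has the same limit components as $x$ for all $\lambda$. In Theorem \ref{thm:HM} the point $u$ may depend on $\lambda$. In particular, each irreducible component of $X\ssm U$ is the closure of a stratum. For the maximal torus acting on a flag variety, these components are thus Weyl translates of Schubert varieties.
\end{rem*}

The components of the fixed loci of cocharacters make sense for any reductive group, and in GIT they determine stability. One might therefore hope for the same results for all reductive groups. However, tori are the only groups for which they hold.

\begin{mthm}\label{thm:G}
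Let $G$ be a connected reductive group over an algebraically closed field of characteristic $0$ that is not a torus. There exist a smooth projective $G$-variety $X$, an invariant open subset $U$ that is a $G$-torsor over a smooth projective curve, and points $x\in U$ and $z\notin U$ with the following property. For every $g\in G$ and every cocharacter $\lambda$ of $G$, the limits $(g.x)_\lambda$ and $(g.z)_\lambda$ lie in the same component of $X^\lambda$.
\end{mthm}

By Theorem \ref{thm:HM}, such a set $U$ is not of the form $\bigcap_g g.U'$ for an open set $U'$ with a proper good quotient by a maximal torus. For $\mathrm{SL}_2$ sets of this form were studied in \cite{BBSw}, and we do not claim this consequence as new in that case.

Our proof of (1)$\Rightarrow$(3) uses the idea of \cite{HZ} to detect the points of $U$ by equivariant cycle classes. We compute these classes by degenerating the diagonal of $X$, which requires neither a polarization nor Hodge theory. Multiplying $X$ by $\bP^r$ reduces good quotients to geometric ones. For Theorem \ref{thm:HM} we use a different, local argument. An arc through an unstable point $x$ can be moved into $U$ by a rational cocharacter. This cocharacter depends continuously on the valuation defined by the arc. If all strata through $x$ met $U$, the contractibility of their spaces of valuations would give a null-homotopy of the antipodal map of a sphere. Both arguments use smoothness, and we make no claim about singular spaces.

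\subsection*{Notation and conventions}
We assume $r\geq1$ and write $M$ and $N$ for the character and cocharacter lattices of $T$. A function $f$ has weight $\chi_f\in M$ if $f(t.x)=\chi_f(t)f(x)$. Cohomology has coefficients in $\bQ_\ell$, $\ell\neq\operatorname{char}k$, in case (A) and in $\bQ$ in case (B). We write $\chi_c$ for the compactly supported Euler characteristic of polyhedral sets.

In case (B) we put $k=\bC$. Open sets are open in the classical topology, proper means compact and Hausdorff, subvarieties are analytic, and constructible sets are finite Boolean combinations of closed subvarieties. A good quotient is an analytic Hilbert quotient. By the slice theorem \cite{Snow}, this is a map that is, locally on the target, the restriction of the quotient map of an affine $T$-variety over an open subset. Good quotient maps send closed invariant sets to closed sets, in either topology \cite{Ne}. A good quotient is geometric if its fibers are orbits.

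\section{Moment measures without a polarization}

In this section we define the moment complex in terms of fans instead of polytopes, and compare the result with the usual definition.

\subsection{Recollection on torus actions}\label{sec:charts}
We fix a finite cover of $X$ by invariant open sets $W$, called \emph{charts}, each embedded equivariantly into a representation $V$ as a closed subvariety of the preimage of an open subset of $V\mmod T$. In case (A) such a cover exists by Sumihiro's theorem \cite{Su}. In case (B) we take small linearizing neighborhoods of fixed points. These cover $X$, because limits along cocharacters exist, so that every orbit closure contains a fixed point. The \emph{coordinates} of a chart are the elements of a fixed basis of $V^*$ consisting of weight vectors.

A cocharacter is \emph{generic} if it pairs non-trivially with all non-zero weights of coordinates. In this case $X^\lambda=X^T$. We fix a smooth complete fan $\Sigma$ in $N_\bR$ such that each of these weights has constant sign on the relative interior of each cone, and denote its toric variety by $Y$.

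Let $\lambda$ lie in the relative interior of $\sigma\in\Sigma$. A chart containing $x_\lambda$ contains $x$, and the weights of the coordinates that do not vanish at $x$ lie in $\sigma^\vee$. Hence $x_\lambda=:x_\sigma$ only depends on $\sigma$, and the orbit map of $x$ extends to a morphism
$$\phi_x\colon Y\to X.$$
In particular $\overline{T.x}=\bigcup_\sigma T.x_\sigma$.

Each stratum $X^+(\lambda,Z)$ is smooth and connected, being a bundle of affine spaces over $Z$. If $x_\lambda\in Z\cap W$, then near $x$ the stratum is the zero set of the coordinates $f$ of $W$ with $\lr{\chi_f,\lambda}<0$. In case (A) this is \cite{BB73}. In case (B) it is immediate from the linear charts, which we use to give the stratum its manifold structure. If $\tau$ is a face of $\sigma$, then $(x_\tau)_\sigma=x_\sigma$. Therefore each stratum is a disjoint union of strata for a generic cocharacter.

\subsection{Degenerations and the moment complex}
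An \emph{arc} $\gamma$ is a morphism $\Spec k[[s]]\to X$ in case (A) and a holomorphic germ $(\bC,0)\to X$ in case (B). It lies \emph{generically} in a subset if it maps the complement of the origin to this subset. Every point in the closure of a constructible set is the origin of an arc lying generically in the set. For $w=\lambda/n\in N_\bQ$, with $n>0$, we put
$$\gamma_w:=\lim_{s\to0}\lambda(s).\gamma(s^n).$$
So $\gamma_0=\gamma(0)$, and for constant arcs we recover the notation $x_\lambda$. The next lemma is the familiar description of toric degenerations, cf.\ \cite[Chapter IV]{KKMS}.

\begin{lem}\label{lem:complex}
Let $\gamma$ be an arc.
\begin{enumerate}
\item There is a finite rational polyhedral complex $\Pi(\gamma)$ with support $N_\bR$ such that the fibers of $w\mapsto\gamma_w$ are the sets of rational points in the relative interiors of the polyhedra $P\in\Pi(\gamma)$. The corresponding points $\gamma_P$ lie in distinct orbits.
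\item For $w\in N_\bQ$, $\lambda\in N$ and small rational $\epsilon>0$ we have $\gamma_{w+\epsilon\lambda}=(\gamma_w)_\lambda$. Hence $\dim T.\gamma_P=r-\dim P$, and the orbits in $\overline{T.\gamma_P}$ are the $T.\gamma_Q$ with $Q\supseteq P$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $W$ be a chart containing one of the points $\gamma_w$. Then $\gamma$ lies generically in $W$, and $\gamma_w\in W$ if and only if $w$ belongs to
\begin{equation}\label{eq:PW}
P_W:=\{w\in N_\bR\mid \ord f(\gamma)+\lr{\chi_f,w}\geq0\text{ for all coordinates }f\}.
\end{equation}
Here we use that all limits that exist in $V$ have the same image in $V\mmod T$. The value $f(\gamma_w)$ is the leading coefficient of $f(\gamma)$ if the inequality for $f$ is an equality, and is $0$ otherwise. So the fibers over $W$ are given by the relatively open faces of $P_W$, and different faces give points with different sets of non-zero coordinates. The faces of all the $P_W$ therefore form a complex as in (1).

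For (2) choose $W$ containing $(\gamma_w)_\lambda$. Then $w\in P_W$, and $\lr{\chi_f,\lambda}\geq0$ whenever the inequality for $f$ is an equality at $w$. Thus $w+\epsilon\lambda\in P_W$, and the two points have the same coordinates.
\end{proof}

For a point $x$, viewed as a constant arc, $\Pi(x)$ is a complete fan whose cones may contain lines. Its maximal cones correspond to the fixed points in $\overline{T.x}$.

\begin{defn}[Moment complex]
The \emph{cell} $c=\cell(x)$ is the fan $\Pi(x)$ in which each maximal cone $P$ is labelled by the component of $X^T$ containing $x_P$. We put $\dim c:=\dim T.x$. For generic $\lambda$ we write $c(\lambda)\in\pi_0(X^T)$ for the label of the cone containing $\lambda$. The \emph{faces} of $c$ form the family $(\cell(x_P))_{P\in\Pi(x)}$. The \emph{moment complex} $\cC(X)$ is the set of all cells.
\end{defn}

By Lemma \ref{lem:complex}, the dimension and the faces only depend on $c$.

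\begin{lem}\label{lem:constr}
There is a finite partition of $X$ into connected locally closed subvarieties on which the maps $x\mapsto x_\sigma$ are morphisms and the cell is constant.
\end{lem}
\begin{proof}
By noetherian induction it suffices to find a dense Zariski open subset of this kind in each irreducible closed subvariety $Z$. Choose a non-empty smooth open $O\subseteq Z$ such that each chart contains $O$ or is disjoint from it, and each coordinate vanishes everywhere or nowhere on $O$. Then the $\phi_x$ form a morphism $Y\times O\to X$.

In case (B) the action defines a meromorphic map $Y\times Z\dashrightarrow X$. The image in $Z$ of its indeterminacy locus is a closed subvariety missing $O$. So in both cases we may take $O$ to be Zariski open. The labels are constant on $O$, as it is connected. The fan is determined by the closed conditions $x_\sigma=x_\tau$, so it becomes constant after shrinking $O$.
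\end{proof}

In particular there is a \emph{generic cell} $c_{gen}$. Each arc $\gamma$ lies generically in one part of the partition, whose cell we denote by $\cell(\gamma)$.

\subsection{Subdivisions and moment measures}
The following definition expresses that the closed cell $c$ is the disjoint union of the open cells $c_i$.

\begin{defn}\label{def:mm}
A \emph{subdivision} of a cell $c$ is a finite family of cells $(c_i)_{i\in I}$ such that for all generic $\lambda$ and all $F\in\pi_0(X^T)$
\begin{equation}\label{eq:subdiv}
\sum_{i:\ c_i(-\lambda)=F}(-1)^{\dim c_i}=
\begin{cases}1&\text{if }c(\lambda)=F,\\0&\text{otherwise.}\end{cases}
\end{equation}
A \emph{moment measure} is a map $m\colon\cC(X)\to\{0,1\}$ with $\sum_i m(c_i)=1$ for every subdivision of $c_{gen}$. It is \emph{geometric} if it is supported on cells of maximal dimension.
\end{defn}

For any function $m$ on $\cC(X)$ we write $\overline m(c)$ for the sum of $m$ over the faces of $c$. By induction on the dimension, $\overline m$ determines $m$. For a moment measure we put
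$$U_{(m)}:=\{x\in X\mid \overline m(\cell(x))\neq0\}.$$

\begin{lem}\label{lem:degeneration}
For every arc $\gamma$ the cells $c_P:=\cell(\gamma_P)$, $P\in\Pi(\gamma)$, form a subdivision of $\cell(\gamma)$. In particular the faces of a cell form a subdivision of it.
\end{lem}
\begin{proof}
Fix a generic $\lambda$. For a maximal polyhedron $Q\in\Pi(\gamma)$ let
$$Q':=\{q\in Q\mid q-\epsilon\lambda\in Q\text{ for small }\epsilon>0\}.$$
By Lemma \ref{lem:complex}, the left hand side of \eqref{eq:subdiv} is the sum of $(-1)^r\chi_c(Q')$ over the maximal $Q$ with $\gamma_Q\in F$.

If $\lambda$ is not in the recession cone of $Q$, each line parallel to $\lambda$ meets $Q'$ in a half-open interval or not at all, so that $\chi_c(Q')=0$. Otherwise $\lambda$ lies in the interior of this cone, because it is generic. Then each such line meets $Q'$ in a non-empty open interval, and $\chi_c(Q')=(-1)^r$.

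The second case occurs for exactly one $Q$. For a chart $W$ containing $\gamma_Q$ we have $Q=P_W$. By \eqref{eq:PW}, the $\lambda$-limit of the punctured arc is then obtained by setting the coordinates of non-zero weight to $0$. This defines an arc in $X^T$ with origin $\gamma_Q$. Hence $\gamma_Q$ lies in the component $\cell(\gamma)(\lambda)$.
\end{proof}

\begin{lem}\label{lem:additive}
Let $m$ be a function on $\cC(X)$. Suppose that $m$ is a moment measure, or that $\overline m(c)=\sum_\lambda n_{\lambda,c(\lambda)}$ for constants $n_{\lambda,F}$, where $\lambda$ runs through finitely many generic cocharacters. Then for every subdivision $(c_i)$ of any cell $c$
\begin{equation}\label{eq:additive}
\sum_i m(c_i)=\overline m(c).
\end{equation}
\end{lem}
\begin{proof}
In the first case write $c=\cell(\gamma_0)$ for an arc with $\cell(\gamma)=c_{gen}$. The resulting subdivision of $c_{gen}$ contains the faces of $c$ as a subfamily. Replacing this subfamily by $(c_i)$ does not change the sums in \eqref{eq:subdiv}, so it gives another subdivision of $c_{gen}$. Both have mass $1$, which proves \eqref{eq:additive}.

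In the second case put $m'(c):=(-1)^{\dim c}\sum_\lambda n_{\lambda,c(-\lambda)}$. By \eqref{eq:subdiv} we have $\sum_i m'(c_i)=\overline m(c)$ for every subdivision. Applying this to the faces of $c$ shows that $m'=m$.
\end{proof}

The second case is modelled on valuations of polytopes. Compare the role of Schubert matroids in \cite{DF}.

\subsection{Geometric realization}\label{sec:polytopes}
This subsection is not used in the proofs. Suppose that $X$ is K\"ahler, or carries a linearized line bundle that is ample on $\bG_m$-orbit closures. The moment map, respectively the weights, give a map $\mu\colon\pi_0(X^T)\to M_\bR$. The images of the labels of a cell $c$ are the vertices of a polytope $|c|$ whose normal fan is the fan of $c$ (\cite[Theorem 2]{At}, \cite[Section 2.3]{HZ}). So a cell is determined by its set of labels, and $\cC(X)$ is the usual moment complex. We choose signs so that $\lambda$ is minimal on $|c|$ at $\mu(c(\lambda))$.

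Suppose that $|c|$ is the disjoint union of the relative interiors of polytopes $|c_i|$, and that the \emph{labels match}: vertices of $c$ and the $c_i$ that lie at the same point have the same label. Then $(c_i)$ is a subdivision. Indeed, perturb $\lambda$ so that it separates the vertices, let $F$ be one of the labels and put $a=\lr{\mu(F),\lambda}$. For small $\epsilon>0$ consider the additive function
$$S\mapsto\chi_c(S\cap\{\lambda=a\})-\chi_c(S\cap\{\lambda=a-\epsilon\}).$$
Its values on the open polytopes sum to the left hand side of \eqref{eq:subdiv}, and its value on $|c|$ is the right hand side.

Conversely, every subdivision gives a partition of $|c|$. For $p\in M_\bR$, the set of $w\in N_\bR$ with $\min_{|c|}w>\lr{p,w}$ is empty if $p\in|c|$, and is a non-empty open convex set otherwise. Cutting it along $\Sigma$ and taking $\chi_c$ writes $\one_{|c|}(p)$ in the form $\sum_\lambda n_{\lambda,c(\lambda)}$, so that Lemma \ref{lem:additive} applies. For the subdivisions of Lemma \ref{lem:degeneration} the labels match, as all vertices are members of the family.

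It follows that our moment measures are exactly the maps $m\colon\cC(X)\to\{0,1\}$ with $\overline m(c_{gen})=1$ that are additive for partitions of open cells into open cells with matching labels. One direction is \eqref{eq:additive}. For the other, such a map satisfies the hypothesis of Proposition \ref{prop:sufficient}, so it is a moment measure by Theorem \ref{thm:mm}. This is the sense in which we read the definition in \cite{HZ}, where the normalization and the matching of labels are not spelled out. The normalization excludes, for example, the function on $\cC(\bP^1)$ that is supported on both fixed points.

\section{Quotients attached to moment measures}

In the polarized case the following statement goes back to Bia\l ynicki-Birula and Sommese, see also \cite[Section 3]{HZ}. We give a proof that applies to both (A) and (B).

\begin{prop}\label{prop:sufficient}
Let $m\colon\cC(X)\to\{0,1\}$ satisfy $\overline m(c_{gen})=1$, and assume \eqref{eq:additive} for the subdivisions defined by arcs. Then $U:=U_{(m)}$ is a non-empty Zariski open subset that admits a proper good quotient. For every arc $\gamma$ lying generically in $U$ there is a polyhedron $P\in\Pi(\gamma)$ such that
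\begin{equation}\label{eq:S}
\gamma_w\in U\iff w\in P.
\end{equation}
\end{prop}
\begin{proof}
For every arc we have
$$\overline m(\cell(\gamma_0))\leq\sum_{P\in\Pi(\gamma)}m(c_P)=\overline m(\cell(\gamma)).$$
Hence $\overline m\leq1$, and the constructible set $X\ssm U$ is closed. If $\gamma$ lies generically in $U$, exactly one $P$ has $m(c_P)=1$, and \eqref{eq:S} follows from Lemma \ref{lem:complex}.

For constant arcs this says that the orbit closure of $x\in U$ contains a unique orbit $O(x)$ that is closed in $U$. For general $\gamma$ it gives $O(\gamma_w)=T.\gamma_P$ for all $\gamma_w\in U$.

\step{Step 1: The closure of the orbit relation.}
Let $\Gamma\subseteq Y\times X\times X$ be the closure of the graph of the action. Its image $R\subseteq X\times X$ is the closure of the set of pairs $(x,t.x)$. We claim that
\begin{equation}\label{eq:R}
(y,z)\in R\cap(U\times U)\implies O(y)=O(z).
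\end{equation}
Choose an arc $(t,\gamma,t.\gamma)$ in $\Gamma$ that lies generically in the graph and has its origin over $(y,z)$. Write $t$ as the product of $\lambda(s)$, for some $\lambda\in N$, and an arc in $T$. Then $y=\gamma_0$ and $z\in T.\gamma_\lambda$, which proves the claim.

\step{Step 2: In case {\rm(B)}, a compact subset of $U$ meets all orbits of $U$.}
We may assume $U\neq X$. Take the distance induced by a real analytic embedding of $X$ into a Euclidean space. As $\Gamma$ is compact and analytic, the set
$$\{(y,\epsilon)\in U\times(0,1]\mid \operatorname{dist}(t.y,X\ssm U)\leq\epsilon\text{ for all }t\in T\}$$
is subanalytic \cite{BM}. If the assertion fails, it contains points with arbitrarily small $\epsilon$. Curve selection gives a real analytic curve $(\gamma(s),\epsilon(s))$ with $\epsilon(0)=0$ that lies in this set for small $s>0$. The complexification of $\gamma$ is an arc lying generically in $U$ for which no $\gamma_w$ lies in $U$. This contradicts \eqref{eq:S}.

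\step{Step 3: Construction of the quotient.}
Let $O$ be a closed orbit of $U$. It has an invariant open neighborhood $W_0\subseteq U$ with a good quotient $p_0\colon W_0\to W_0\mmod T$. In case (A) we take $W_0$ affine. In case (B) we choose a chart $W\subseteq V$ containing $O$ and invert the coordinates that do not vanish on $O$. This gives an affine variety $V'$ in which $O$ is closed, and we let $W_0$ be the preimage of a small neighborhood of the image of $O$ in $V'\mmod T$.

We claim that the invariant set
$$B:=\{y\in U\mid \overline{T.y}\cap U\not\subseteq W_0\}$$
is closed in $U$. Let $y\in U$ lie in its closure. It suffices to find $z\in U\ssm W_0$ with $(y,z)\in R$, because then $O(y)=O(z)$ is disjoint from $W_0$.

In case (A) the set $B$ is constructible by Lemma \ref{lem:constr}. Choose an arc $\gamma$ with origin $y$ that lies generically in $B$. The limit of its generic point along some cocharacter defines an arc $\delta$ lying generically in $U\ssm W_0$. By \eqref{eq:S} some $z=\delta_w$ lies in $U$, and this point has the required properties. In case (B) choose $y_n\to y$ in $B$ and $z_n\in\overline{T.y_n}\cap(U\ssm W_0)$. By Step 2, translates of a subsequence of the $z_n$ converge to a point $z$ as required.

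Now put $W_1:=W_0\ssm p_0^{-1}(p_0(B\cap W_0))$. This is an open neighborhood of $O$. A point $y\in U$ lies in $W_1$ if and only if $O(y)\subseteq W_1$, and the fibers of $p_0$ on $W_1$ are the fibers of $y\mapsto O(y)$. So the intersection of two such sets is the preimage of an open subset in each of their quotients. The quotients therefore glue to a good quotient $p\colon U\to U\mmod T$, which is not yet known to be separated.

\step{Step 4: Properness.}
In case (B), suppose that the images of two closed orbits $T.y$ and $T.z$ have no disjoint neighborhoods. Then any two invariant neighborhoods of $y$ and $z$ meet. So $(y,z)\in R$, and the orbits agree by \eqref{eq:R}. Compactness follows from Step 2.

In case (A) it suffices to check the valuative criterion for $k[[s]]$. After a finite extension, a $k((s))$-point $q$ of $U\mmod T$ lifts to $U$ and defines an arc $\gamma$ in $X$. By \eqref{eq:S} it has an extension with special point $p(\gamma_P)$. Take any extension, and let $W$ be the preimage of an affine neighborhood of its special point. Then all invariant functions on $W$ are integral on $\gamma$. Use homogeneous generators of $\cO(W)$ as coordinates in \eqref{eq:PW}. By Farkas' lemma this system has a rational solution $w$. The special point is thus $p(\gamma_w)=p(\gamma_P)$, so the extension is unique.
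\end{proof}

\section{Equivariant classes of orbits and proof of Theorem \ref{thm:mm}}

We first reduce to finite stabilizers. A similar auxiliary product is used for a different purpose in \cite[Appendix A]{HZ}, and in \cite{Z3}. Let $T$ act on $\bP^r$ so that the homogeneous coordinates have weights $0,e_1,\dots,e_r$, for a basis $e_i$ of $M$, and put $y_0=[1:\dots:1]$.

\begin{lem}\label{lem:reduction}
If $U\subseteq X$ admits a proper good quotient, there is an invariant open subset $U'\subseteq X\times\bP^r$ with finite stabilizers and a proper geometric quotient such that
$$U\times\{y_0\}\subseteq U'\subseteq U\times\bP^r.$$
\end{lem}
\begin{proof}
For $x\in U$ let $K(x)\subseteq M_\bR$ be the cone dual to $\{\lambda\mid x_\lambda\in U\}$. For $y\in\bP^r$ let $\Delta(y)$ be the convex hull of the weights of the non-zero coordinates of $y$. Only finitely many polyhedra $K(x)+\Delta(y)$ occur. Choose a rational point $\theta\in\Delta(y_0)$ that lies in none of those of dimension less than $r$, and put
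$$U':=\{(x,y)\in U\times\bP^r\mid\theta\in K(x)+\Delta(y)\}.$$

Locally on $U\mmod T$ the quotient map is that of an affine variety $W$. There $K(x)$ is generated by the weights of the homogeneous functions that do not vanish at $x$. So $U'$ is locally the semistable locus of $W\times\bP^r$ for $\cO(1)$ with the linearization shifted by $\theta$. Hence $U'$ is open and has a good quotient that is proper over $U\mmod T$. The dimension of the orbit of $(x,y)$ is that of $K(x)+\Delta(y)$, which is $r$ on $U'$.
\end{proof}

\begin{prop}\label{prop:linear}
If $U\subseteq X$ admits a proper good quotient, then $\one_U$ is a $\bQ$-linear combination of characteristic functions of strata.
\end{prop}
\begin{proof}
The product $X\times\bP^r$ is again of type (A) or (B), and its strata are products of strata. So the statement for $U'$ implies the one for $U$, by restriction to $X\times\{y_0\}$. We may thus assume that $U$ has finite stabilizers and a proper geometric quotient. The action on $U$ is then proper. Put $d:=\dim X-r$ and
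$$\alpha_x:=\phi_{x,*}(1)\in H^{2d}_T(X).$$

\step{Step 1: The classes $\alpha_x$ detect $U$.}
This is the argument of \cite[Section 5]{HZ}. If $x\notin U$, the image of $\phi_x$ is disjoint from $U$, and $\alpha_x|_U=0$. If $x\in U$, then $\phi_x^{-1}(U)=T$, so $\alpha_x|_U$ is the class of the proper orbit map $T\to U$. These maps form the proper family $T\times U\to U\times U$, so the class is locally constant in $x$. For general $x$ it corresponds, under $H_T^{2d}(U)\cong H^{2d}(U\mmod T)$, to a positive multiple of the class of a smooth point. As $U\mmod T$ is proper of dimension $d$, the normalized traces on its components define a linear form $\deg$ on $H_T^{2d}(X)$ with
$$\deg(\alpha_x)=\one_U(x)\quad\text{for all }x\in X.$$

\step{Step 2: Degeneration of the diagonal.}
Let $Z\subseteq X\times X$ be an irreducible closed subvariety that is invariant under a subtorus $S\subseteq T\times T$, and let $\lambda$ be a cocharacter of $T\times T$. The closure of $\bigcup_t\{t\}\times\lambda(t).Z$ in $\bP^1\times X\times X$ is a subvariety. In case (B) this holds because the action is meromorphic. Its fiber over $0$ is a cycle that is invariant under $S$ and $\lambda$ and has the same $S$-equivariant class as $Z$.

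Start with the diagonal of $X$ and the diagonal torus, and apply this $r$ times. We find that the class of the diagonal in $H_T^*(X\times X)$ is the restriction of a class
$$\sum_j a_j\otimes b_j\in H^*_{T\times T}(X\times X)=H_T^*(X)\otimes H_T^*(X).$$
As usual for a decomposition of the diagonal (cf.\ \cite{ES}), this gives
$$\alpha=\sum_j\Big(\int_X\alpha\, a_j\Big)b_j\qquad\text{for all }\alpha\in H_T^*(X).$$

\step{Step 3: Localization on $Y$.}
For a maximal cone $\sigma\in\Sigma$ let $e_\sigma$ be the Euler class of the tangent space of $Y$ at the corresponding fixed point. The localization formula gives
$$\int_X\alpha_x\,a_j=\int_Y\phi_x^*a_j=\sum_{\sigma\text{ maximal}}\frac{a_j|_{x_\sigma}}{e_\sigma}.$$
The restriction $a_j|_{x_\sigma}\in H^*(BT)$ only depends on the component of $X^T$ containing $x_\sigma$.

Now let $x_i\in X$ and $q_i\in\bQ$ be finitely many points and numbers with $\sum_iq_i\one_C(x_i)=0$ for all strata $C$. The last two formulas give $\sum_iq_i\alpha_{x_i}=0$, and Step 1 gives $\sum_iq_i\one_U(x_i)=0$. As there are only finitely many strata, $\one_U$ lies in the span of the $\one_C$.
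\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:mm}]
The implication (1)$\Rightarrow$(3) follows from Proposition \ref{prop:linear}, as each fiber of a good quotient contains a unique closed orbit. Lemmas \ref{lem:degeneration} and \ref{lem:additive} and Proposition \ref{prop:sufficient} give (2)$\Rightarrow$(1).

Assume (3). Decomposing the strata into strata for generic cocharacters, we can write $\one_U(x)=\sum_\lambda n_{\lambda,\cell(x)(\lambda)}$. Let $m$ be the function on $\cC(X)$ with $\overline m(\cell(x))=\one_U(x)$. By assumption, $\one_U(x)$ is also the number of orbits in $\overline{T.x}$ that are closed orbits of $U$. By induction on $\dim T.x$ we see that $m(\cell(x))$ is $1$ if $T.x$ is a closed orbit of $U$ and is $0$ otherwise. As $U$ is open and non-empty, $\overline m(c_{gen})=1$. So $m$ is a moment measure by Lemma \ref{lem:additive}, and $U=U_{(m)}$.

The measure is unique, because $U$ determines $\overline m$. Finally, a good quotient of the irreducible space $U$ is geometric if and only if all closed orbits have maximal dimension.
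\end{proof}

\section{Proof of Theorem \ref{thm:HM}}

We may assume $U\neq\varnothing$. Let $U'$ be as in Lemma \ref{lem:reduction} and let $x\notin U$. A stratum through $(x,y_0)$ that is disjoint from $U'$ meets $X\times\{y_0\}$ in a stratum through $x$ that is disjoint from $U$. We may therefore assume throughout this section that $U$ has finite stabilizers and a proper geometric quotient $p\colon U\to U\mmod T$.

By Theorem \ref{thm:mm} and Proposition \ref{prop:sufficient}, the set $U$ is Zariski open and \eqref{eq:S} holds. The polyhedron in \eqref{eq:S} is now a point. Thus, for each arc $\gamma$ lying generically in $U$, there is a unique
$$\Lambda(\gamma)\in N_\bQ\quad\text{with}\quad\gamma_{\Lambda(\gamma)}\in U.$$
We first express $\Lambda$ in terms of ideals.

\begin{lem}\label{lem:ideals}
There is an integer $e\geq1$ such that for every $\chi\in eM$ there are coherent ideals $I_\chi,J_\chi\subseteq\cO_X$, trivial on $U$, with
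$$\lr{\chi,\Lambda(\gamma)}=\ord_\gamma I_\chi-\ord_\gamma J_\chi$$
for all arcs $\gamma$ lying generically in $U$.
\end{lem}
\begin{proof}
Let $e$ annihilate the finitely many stabilizer group schemes of points of $U$. Then $\chi\in eM$ defines a function on each orbit of $U$. By linear reductivity, each point of $U\mmod T$ has a neighborhood $\Omega$ such that $p^{-1}(\Omega)$ carries an invertible function $u$ of weight $\chi$.

In case (B) we have to check that $p$ and $u$ are meromorphic. The closure of $\{(\chi(t),x,t.x)\}$ in $\bP^1\times X\times p^{-1}(\Omega)$ is analytic. Dividing the first coordinate by the value of $u$ at the third, we obtain the closure of $\{(u(x)^{-1},x,t.x)\}$. This set is invariant for the action on the third factor. Its image in $\bP^1\times X\times\Omega$ is therefore analytic, and it is the closure of the graph of $(u^{-1},p)$.

By flattening (\cite{RG} in case (A), \cite{Hi} in case (B)), the map $p$ extends to a morphism $p'\colon X'\to U\mmod T$ on the blow-up $b\colon X'\to X$ of an ideal $\fa$ that is trivial on $U$. Multiplying $\fa$ by the ideal of $X\ssm U$, we may assume that its zero set is $X\ssm U$. The meromorphic functions $u^{-1}$ on the sets $p'^{-1}(\Omega)$ differ by units. They define a Cartier divisor $D$ on $X'$ that is trivial over $U$.

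Lift $\gamma$ to $X'$ and choose $\Omega$ containing the image of its origin, which is $p(\gamma_{\Lambda(\gamma)})$. As $u(\gamma_{\Lambda(\gamma)})\neq0$, we get
$$\lr{\chi,\Lambda(\gamma)}=-\ord u(\gamma)=\ord_\gamma D.$$
Write $\fa\cO_{X'}=\cO(-E)$. For large $n$ the sheaf $\cO(-D-nE)$ is an ideal that is generated by its sections locally over $X$. So we can take $I_\chi=b_*\cO(-D-nE)$ and $J_\chi=\fa^n$.
\end{proof}

We choose these ideals for a basis of $eM$ and define them for all other $\chi\in eM$ by taking the corresponding products.

Fix $x\notin U$. For $\sigma\in\Sigma$ let $C_\sigma$ be the stratum through $x$ for a cocharacter in the relative interior of $\sigma$. In particular $C_0=X$. \emph{We assume that every $C_\sigma$ meets $U$, and derive a contradiction.}

Let $\cV_\sigma$ be the set of multiplicative ultrametric seminorms $\nu=|\cdot|_\nu$ on $\widehat\cO_{X,x}$ that
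\begin{itemize}
\item are at most $1$, and are less than $1$ on the maximal ideal,
\item vanish on the ideal of $C_\sigma$, and
\item do not vanish identically on the ideal of $X\ssm U$.
\end{itemize}
We give it the topology of pointwise convergence. If $\tau$ is a face of $\sigma$, the equations in a chart containing $x_\sigma$ show that $C_\sigma\subseteq C_\tau$ near $x$. Hence $\cV_\sigma\subseteq\cV_\tau$.

For an ideal $I$, the maximum $|I|_\nu$ of $\nu$ on a set of generators is continuous in $\nu$. It is positive on $\cV_0$ if $I$ is trivial on $U$. Thus
$$\lr{\chi,\Lambda(\nu)}:=\log|J_\chi|_\nu-\log|I_\chi|_\nu$$
defines a continuous map $\Lambda\colon\cV_0\to N_\bR$.

\begin{lem}\label{lem:avoid}
For every $\sigma\in\Sigma$ we have $\Lambda(\cV_\sigma)\cap\sigma=\varnothing$.
\end{lem}
\begin{proof}
We begin with an arc $\gamma$ in $C_\sigma$ that has origin $x$ and lies generically in $U$. In a chart containing $x_\sigma$, the weights of the coordinates that do not vanish on $\gamma$ lie in $\sigma^\vee$. For rational $w\in\sigma$ we thus have $\gamma_w=x_w$. This point lies in $\overline{T.x}$, which is disjoint from $U$. So $\Lambda(\gamma)\notin\sigma$.

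Now suppose that $\nu\in\cV_\sigma$ has $\Lambda(\nu)\in\sigma$. Let $\chi_1,\dots,\chi_n\in eM$ generate the cone $\sigma^\vee$, and let $I_i,J_i$ be the corresponding ideals. Then $0<|I_i|_\nu\leq|J_i|_\nu$. Let $C'\to C_\sigma$ be the blow-up of $\prod_iI_iJ_i(I_i+J_i)$. The seminorm $\nu$ defines a local homomorphism from $\cO_{C_\sigma,x}$ to a valuation ring, in which this ideal is non-zero. It therefore has a center $\xi$ on the blow-up of $\Spec\cO_{C_\sigma,x}$, lying over $x$.

At $\xi$ the ideals $I_i$, $J_i$ and $I_i+J_i$ are invertible, so one of $I_i$ and $J_i$ contains the other. If $J_i=gI_i$, then $|g|_\nu=1$ and $g$ is a unit. Hence $I_i\subseteq J_i$ at $\xi$ for all $i$. This condition is open, so it also holds at a closed point of $C'$ over $x$. Choose an arc through this point that lies generically over $U$. Its image $\gamma$ in $C_\sigma$ has origin $x$ and satisfies $\lr{\chi_i,\Lambda(\gamma)}\geq0$ for all $i$, by Lemma \ref{lem:ideals}. This contradicts the first paragraph.
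\end{proof}

The next lemma uses the smoothness of the strata. Its proof is Berkovich's contraction of a polydisc \cite[Section 6.1]{Be}.

\begin{lem}\label{lem:contractible}
Each $\cV_\sigma$ is non-empty and contractible.
\end{lem}
\begin{proof}
Write $\widehat\cO_{C_\sigma,x}=k[[z_1,\dots,z_n]]$. As $C_\sigma$ is smooth, connected and meets $U$, the ideal of $X\ssm U$ has non-zero image in this ring, and $n\geq1$. So the seminorms $g_\rho\colon f\mapsto\rho^{\ord f}$, for $0<\rho<1$, lie in $\cV_\sigma$.

Expand $f(z+z')=\sum_\alpha(D_\alpha f)(z)\,z'^\alpha$. For $\nu\in\cV_\sigma$ and $0\leq\rho<1$ put
$$|f|_{\nu,\rho}:=\max_\alpha|D_\alpha f|_\nu\,\rho^{|\alpha|}.$$
This is the pull-back of a Gauss seminorm under a ring homomorphism, so it is multiplicative. It lies in $\cV_\sigma$, because
$$|f|_\nu\leq|f|_{\nu,\rho}\leq\max(|f|_\nu,\rho).$$
It is continuous in $(\nu,\rho)$, as the term indexed by $\alpha$ is at most $\rho^{|\alpha|}$. For $\rho=0$ it equals $\nu$.

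Suppose that $\rho>\rho(\nu):=\max_i|z_i|_\nu$. Then every term is at most $\rho^{\ord f}$, with equality for some $\alpha$ with $|\alpha|=\ord f$. So the seminorm equals $g_\rho$. Letting $\rho$ run from $0$ to $(1+\rho(\nu))/2$ gives a homotopy from the identity of $\cV_\sigma$ to a map that factors through the interval $(0,1)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:HM}]
Choose a point in the relative interior of each cone of $\Sigma$. Each chain of cones $\sigma_0\subsetneq\dots\subsetneq\sigma_j$ defines a simplex $S$ spanned by the chosen points, and we put $\sigma(S):=\sigma_0$. These simplices triangulate a ball $\mathbb B$ around $0\in N_\bR$, whose boundary consists of the simplices with $\sigma(S)\neq0$.

If $S'$ is a face of $S$, then $\sigma(S')\supseteq\sigma(S)$, and so $\cV_{\sigma(S')}\subseteq\cV_{\sigma(S)}$. By Lemma \ref{lem:contractible} and induction over the skeleta, there is a continuous map $g\colon\mathbb B\to\cV_0$ with $g(S)\subseteq\cV_{\sigma(S)}$ for all $S$. By Lemma \ref{lem:avoid}, the map $h:=\Lambda\circ g$ satisfies
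$$h(S)\subseteq N_\bR\ssm\sigma(S).$$
In particular $h$ takes values in $N_\bR\ssm\{0\}$, so that $h|_{\partial\mathbb B}$ is null-homotopic in this space.

As the cones of $\Sigma$ are strictly convex, we also have $-S\subseteq N_\bR\ssm\sigma(S)$ for each simplex $S$ of $\partial\mathbb B$. For $\sigma\neq0$ the set $N_\bR\ssm\sigma$ is contractible, since it is star-shaped with respect to $-v$ for any non-zero $v\in\sigma$. A second induction over the skeleta gives a homotopy from $h|_{\partial\mathbb B}$ to $-\mathrm{id}$ that maps each $S\times[0,1]$ into $N_\bR\ssm\sigma(S)$. But $-\mathrm{id}\colon\partial\mathbb B\to N_\bR\ssm\{0\}$ is a homotopy equivalence, so it is not null-homotopic. This contradiction shows that some $C_\sigma$ is disjoint from $U$.
\end{proof}

\section{Proof of Theorem \ref{thm:G}}

For a torus, every orbit in an orbit closure is reached by a cocharacter. For other groups this fails, and the example is obtained by blowing up inside the part that is not reached. Let $G$ be as in Theorem \ref{thm:G}.

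\begin{lem}\label{lem:unreached}
There are a smooth projective compactification $\overline G$ of $G$, equivariant for left translations, and a non-empty closed invariant subset $B\subseteq\overline G$ that contains none of the limits $g_\lambda$, for $g\in G$ and $\lambda$ a cocharacter of $G$.
\end{lem}
\begin{proof}
Let $V$ be an irreducible representation of dimension at least $2$, with highest weight vector $v$ and lowest weight vector $v^-$. Let $G$ act on $\bP(\operatorname{End}V)\times\bP(V)$ by $g.([A],[v'])=([gA],[gv'])$. Consider the point $y=([\mathrm{id}],[v])$ and the closed invariant subset
$$B_0:=\{([A],[v'])\mid Av=0,\ \im A\subseteq kv'\}.$$
For a cocharacter $\lambda$ we have $y_\lambda=([\pi],[v'])$, where $\pi$ is the projection to the lowest $\lambda$-weight space of $V$ and $v'$ is the lowest non-zero $\lambda$-weight component of $v$. If $\pi v=0$, then $v'$ lies in a weight space different from $\im\pi$. So $y_\lambda\notin B_0$. By conjugation, the same holds for all $(g.y)_\lambda$.

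On the other hand $\overline{G.y}$ meets $B_0$. For regular dominant $\lambda$ we have $y_\lambda=([v^-\otimes\xi],[v])$, where $\xi$ is the coefficient of $v^-$, so that $\xi(v)=0$. As $V$ is irreducible, a general $g\in G$ satisfies $\xi(g^{-1}v)\neq0$ and $\xi(g^{-1}v^-)\neq0$. The limit of $y_\lambda$ along $g\lambda g^{-1}$ is then $([gv^-\otimes\xi],[gv^-])\in B_0$.

By equivariant resolution there is a smooth projective compactification $\overline G$ to which the orbit map of $y$ extends. We let $B$ be the preimage of $B_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:G}]
Choose a smooth projective curve $C$, a point $0\in C$ and a morphism $\gamma\colon C\to\overline G$ whose image meets $G$ and such that $\gamma(0)\in B$. Let $C^\circ$ be an open neighborhood of $0$ with $\gamma(C^\circ\ssm\{0\})\subseteq G$. Glue $G\times C^\circ$ to $G\times(C\ssm\{0\})$ by $(h,c)\mapsto(h\gamma(c),c)$. This gives a $G$-torsor $U\to C$.

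The same formula on the first piece and the inclusion on the second define an equivariant birational morphism $U\to\overline G\times C$. It is an open immersion away from the fiber $E$ over $0$, and it maps $E$ into $B\times\{0\}$.

Starting from $\overline G\times C$, blow up repeatedly the closure of the image of the generic point of $E$. By Zariski's lemma \cite[Lemma 2.45]{KM}, after finitely many steps the rational map from $U$ is a local isomorphism at this generic point. All centers are invariant and lie over $B\times\{0\}$. Let $X$ be a projective equivariant resolution of the result that is an isomorphism over the smooth locus. Then $X\to\overline G\times C$ is an isomorphism outside $B\times\{0\}$.

The locus where $U\dashrightarrow X$ is a local isomorphism is open and invariant. It contains $U\ssm E$ and meets the orbit $E$, so it is all of $U$. As the map is birational and $U$ is separated, it identifies $U$ with an open subset of $X$.

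Let $x$ and $z$ be the points of $X$ over $(1,c)$ and $(1,0)$, for some $c\neq0$. Then $x\in U$. On the other hand $z\notin U$, because the points of $U$ over $0\in C$ map to $B\times\{0\}$. For all $g$ and $\lambda$, the curve $\{g_\lambda\}\times C$ is disjoint from $B\times\{0\}$ by Lemma \ref{lem:unreached}. It therefore lifts to a connected curve in $X^\lambda$, which contains both $(g.x)_\lambda$ and $(g.z)_\lambda$.
\end{proof}

\end{document}
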